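\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
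\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\len}{length}

\begin{document}

\title[Subgroup growth and characteristic varieties]%
{Subgroup growth, soluble groups,\\ and characteristic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20E07, 20F16; Secondary 20J05, 14G15}
\keywords{Subgroup growth, metabelian group, soluble linear group,
characteristic variety, torsion point}

\begin{abstract}
Let $s_n(G)$ be the number of subgroups of index at most $n$ in a
finitely generated group $G$. We determine the growth type of $s_n(G)$
whenever $G$ is metabelian or, more generally, virtually
nilpotent-by-abelian. This class contains all finitely generated
soluble linear groups. Either the growth is polynomial, or
$\log s_n(G)$ lies between two positive multiples of $n^{\gamma}$,
where $\gamma$ is a rational number read off from characteristic
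varieties in positive characteristic. The exponents of metabelian
groups are exactly the rational numbers in $(0,1]$, and those of
finitely presented metabelian groups are exactly the rational numbers
in $(0,1/2]$. In derived length $3$, every real number in $(0,1]$ is
the exponent of a growth type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{Subgroup growth}
For a finitely generated group $G$, let $s_n(G)$ be the number of its
subgroups of index at most $n$. In the terminology of Lubotzky and
Segal \cite{LS}, the group has \emph{growth type} $f$ if there are
constants $c,C>0$ such that
\begin{equation}
\label{eq:type}
f(n)^{c}\le s_n(G)\le f(n)^{C},
\end{equation}
the upper bound for all large $n$ and the lower bound for infinitely
many $n$. The type is \emph{strict} if both hold for all large $n$.

A basic problem is to find the growth types that occur in a given class
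of groups. Lubotzky, Mann, and Segal \cite{LMS} proved that a finitely
generated, residually finite group has polynomial subgroup growth if
and only if it is virtually soluble of finite rank. Segal \cite{Se1}
and Pyber \cite{Py} realized essentially all faster types, by groups
that involve infinitely many non-abelian finite simple groups.

Much less is known for soluble groups, whose subgroup growth is at most
exponential \cite{Ma}. In 1993, Segal and Shalev \cite{SS} found
finitely presented metabelian groups of type $2^{n^{1/d}}$, for each
integer $d\ge 2$. They also showed that a finitely generated metabelian
group of infinite rank has growth at least $2^{n^{\eps}}$, for some
$\eps>0$; see \cite[Chapter~9]{LS}. Unpublished metabelian examples of
Klopsch have exponents $1-1/d$; see \cite{BSP}. To our knowledge, it
has remained open whether every metabelian group of infinite rank has
a growth type of the form $2^{n^{\gamma}}$, and which exponents
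$\gamma$ occur, either for metabelian groups or for soluble groups in
general. We answer these questions here.

\subsection{Characteristic varieties}
Our starting point is the work of Matei and Suciu \cite{MS}. They
computed the mod $p$ Betti numbers of abelian covers, and counted
certain metabelian quotients, from the torsion points on the
characteristic varieties of $G$ over finite fields. In this way they
enumerated the subgroups of index $2$ and $3$. We use the same
principle as the index tends to infinity.

Let $\K_p$ be the algebraic closure of $\F_p$, and let
$V_1(G,\K_p)\subseteq\Hom(G,\K_p^*)$ be the set of characters with
non-zero first cohomology. In Section~\ref{sec:slopes}, we define
\begin{equation}
\label{eq:gammaintro}
\gamma(G)=\max_{p}\ \max_{W\subseteq V_1(G,\K_p)}
\frac{\dim W}{\dim\langle W\rangle}.
\end{equation}
Here $W$ runs through the irreducible subvarieties of positive
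dimension, $\langle W\rangle$ is the smallest translated subtorus
containing $W$, and an empty maximum is $0$.

In Section~\ref{sec:torsion}, we show that this ratio governs the
number of points, counted with multiplicity, that the varieties have
in a translate of a finite subgroup scheme. The upper bound,
Theorem~\ref{thm:bezout}, is uniform in the prime and in the
translation. It has the shape of the inequality of Larsen and Pink
\cite{LP} for simple algebraic groups. Its proof combines two
well-known devices: short vectors and B\'ezout's theorem, as in
Bombieri--Masser--Zannier \cite{BMZ}, and generic linear combinations
of equations, as in Masser--W\"ustholz \cite{MW}.

\subsection{Counting subgroups}
In Section~\ref{sec:cohomology}, we pass from abelian covers to
arbitrary finite-index subgroups of a nilpotent-by-abelian group. In
Section~\ref{sec:counting}, we count their maximal subgroups by means
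of representations in the affine groups $\F_q\rtimes\F_q^*$. The
outcome is Theorem~\ref{thm:main}. If $G$ is finitely generated and
its commutator subgroup is nilpotent, then either $\gamma(G)=0$ and
the subgroup growth is polynomial, or
\begin{equation}
\label{eq:mainintro}
c\,n^{\gamma(G)}\le \log s_n(G)\le C\,n^{\gamma(G)}
\quad\text{for all large $n$}.
\end{equation}
The dichotomy passes to finite extensions, and so it holds for every
finitely generated soluble linear group, over any field.

\subsection{Metabelian groups}
The number $\gamma(G)$ is rational by definition. In
Section~\ref{sec:metabelian}, we show that every rational number in
$(0,1]$ is the exponent of a metabelian group
(Theorem~\ref{thm:rational}). This requires subvarieties of a torus
over $\K_p$ that have no excess intersection of positive dimension
with any translated subtorus. Using the criterion of Bieri and Strebel
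\cite{BS}, we then prove that the finitely presented metabelian groups
realize exactly the rational numbers in $(0,1/2]$
(Theorem~\ref{thm:fp}). The bound $1/2$ itself was already known; see
\cite[Chapter~9]{LS}.

\subsection{Groups of derived length three}
Rationality fails one step further along the derived series. In
Section~\ref{sec:three}, we construct finitely generated soluble groups
of derived length at most $3$ and growth type $2^{g(n)}$, for any
function $g$ between $n^{\eps}$ and $n^{1-\eps}$ such that
$g(n)/n^{\eps}$ is non-decreasing (Theorem~\ref{thm:three}). In
particular, every real exponent in $(0,1)$ occurs, and soluble groups
have uncountably many growth types. We do not claim that these last
types are strict. Nor do we treat the slowest non-polynomial growth of
general soluble groups, a separate subject surveyed in \cite{Se2}.

Throughout, $\log$ is the logarithm to base $2$, and $N_{\ab}$ is the
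abelianization of a group $N$.

\section{Characteristic varieties and their slopes}
\label{sec:slopes}

We first define the exponent for subvarieties of a torus, then for
modules, and finally for groups.

\subsection{Slopes}
Let $\K$ be an algebraically closed field, $A$ a finitely generated
abelian group, and $\T=\Hom(A,\K^*)$. By a \emph{coset} in $\T$ we
mean a translate of a subtorus. Each irreducible subvariety
$W\subseteq\T$ lies in a smallest coset, denoted $\langle W\rangle$.

\begin{definition}
The \emph{slope} $\sigma(V)$ of a closed subset $V\subseteq\T$ is the
largest value of $\dim W/\dim\langle W\rangle$, where $W\subseteq V$
is irreducible of positive dimension. If $V$ is finite, we put
$\sigma(V)=0$.
\end{definition}

The slope is a rational number in $[0,1]$. If it is not zero, its
denominator is at most $\dim\T$. Whenever $Y$ is a translate of a
closed subgroup of $\T$ and meets $V$, we have
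\begin{equation}
\label{eq:slope}
\dim (V\cap Y)\le \sigma(V)\dim Y.
\end{equation}
The slope of a finite union is the largest of the slopes. A
homomorphism of algebraic groups with finite kernel preserves both
$\dim W$ and $\dim\langle W\rangle$, and so it preserves slopes.

\subsection{Modules and groups}
For a character $\chi$, write $\K_\chi$ for the field $\K$ with the
action given by $\chi$. The \emph{support} of a finitely generated
$\Z A$-module $M$ is
\[
V(M,\K)=\{\chi\in\T\mid \Hom_A(M,\K_\chi)\ne 0\}.
\]
By Nakayama's lemma, this is the zero set in $\T$ of the ideal
$\ann M\subseteq \Z A$. The \emph{first characteristic variety} of a
finitely generated group $G$ is
\[
V_1(G,\K)=\{\chi\in\Hom(G,\K^*)\mid H^1(G,\K_\chi)\ne 0\}.
\]
With $p$ running through the primes, put
\[
\gamma(M)=\max_p\sigma(V(M,\K_p)),\qquad
\gamma(G)=\max_p\sigma(V_1(G,\K_p)).
\]
The next lemma compares the two numbers. It also shows that
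$V_1(G,\K)$ is closed.

\begin{lemma}
\label{lem:support}
Let $G$ be finitely generated, $N$ a normal subgroup with abelian
quotient $A$, and $M=N_{\ab}$.
\begin{enumerate}
\item The $\Z A$-module $M$ is finitely generated, and
$H^1(G,\K_\chi)\cong\Hom_A(M,\K_\chi)$ for every non-trivial character
$\chi$ of $A$. Hence $\gamma(M)\le\gamma(G)$, with equality if
$N=[G,G]$.
\item The number $\gamma(M)$ does not change when $A$ is replaced by a
subgroup $A_0$ of finite index.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $A$ is finitely presented, $N$ is the normal closure of a
finite set. For $\chi\ne 1$, all the groups $H^i(A,\K_\chi)$ vanish.
The isomorphism now comes from the five-term exact sequence.

(2) Restriction of characters to $A_0$ has finite kernel. It maps the
support over $A$ onto the support over $A_0$, because a non-zero space
$\Hom_{A_0}(M,\K_{\chi_0})$ is finite-dimensional, and so contains an
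eigenvector for $A$.
\end{proof}

\section{Torsion points and multiplicities}
\label{sec:torsion}

Every character with values in $\K_p^*$ has finite order. We now
estimate, from below and from above, how much of a variety a finite
group of characters can contain.

\subsection{A lower bound}
Let $\Phi$ be a finite subgroup of $\Hom(G,\K^*)$, where $\K=\K_p$,
and let $H$ be the intersection of the kernels of its elements. Then
$G/H$ is abelian of order $\abs{\Phi}$, which is prime to $p$.
Shapiro's lemma gives
\begin{equation}
\label{eq:shapiro}
\dim_{\F_p}H^1(H,\F_p)=\sum_{\chi\in\Phi}\dim_{\K}H^1(G,\K_\chi).
\end{equation}
This is the abelian case of \cite[Theorem~4.6]{MS}.

\begin{prop}
\label{prop:lower}
Let $G$ be any finitely generated group with $\gamma(G)>0$. There is a
constant $c>0$ such that $\log s_n(G)\ge c\,n^{\gamma(G)}$ for all
large $n$.
\end{prop}

\begin{proof}
Choose $p$ and an irreducible $W\subseteq V_1(G,\K_p)$ with
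$\gamma(G)=a/b$, where $a=\dim W$ and $b=\dim\langle W\rangle$. Write
$W=yW_0$, with $W_0$ contained in a subtorus $T\cong(\K_p^*)^b$. The
variety $W_0$ is defined over a finite field $\F_q$.

Let $\Phi_k$ be the group generated by $y$ and $T(\F_{q^k})$. Its
order is at most $dq^{kb}$, where $d$ is the order of $y$. By the
Lang--Weil estimate \cite{LW}, the ratio $\abs{W_0(\F_{q^k})}/q^{ka}$
tends to $1$. Thus $\Phi_k$ contains at least $q^{ka}/2$ points of
$W$, for $k$ large. By \eqref{eq:shapiro}, the corresponding subgroup
$H$ has $\dim H^1(H,\F_p)\ge q^{ka}/2$. Counting the normal subgroups
of index $p$ in $H$, we find
\[
\log s_n(G)\ge \tfrac12 q^{ka}-1\qquad\text{for } n\ge pdq^{kb}.
\]
For given $n$, take the largest such $k$.
\end{proof}

\subsection{An upper bound}
A count of points will not do in the other direction, since the index
of a subgroup may be divisible by $p$. We measure modules as follows.

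\begin{definition}
Let $\Lambda$ be a finitely generated free abelian group, and $X$ a
$\Z\Lambda$-module. Put
\[
\mu_\Lambda(X)=\sup\ \dim_{\K}\Hom_\Lambda(X,\K_\chi),
\]
where $\K$ runs through the fields $\K_p$, and $\chi$ through
$\Hom(\Lambda,\K^*)$.
\end{definition}

We use B\'ezout's inequality in the following form
\cite[\S12.3]{Fu}. Given $r$ polynomials in $r$ variables, the lengths
of the local rings of their zero scheme at its isolated points add up
to at most the product of the degrees.

\begin{theorem}
\label{thm:bezout}
Let $M$ be a finitely generated $\Z[\Z^r]$-module. There is a constant
$C$ such that, for every subgroup $\Lambda\le\Z^r$ of finite index,
\[
\mu_\Lambda(M)\le C\abs{\Z^r:\Lambda}^{\gamma(M)}.
\]
\end{theorem}

\begin{proof}
Put $\gamma=\gamma(M)$ and $m=\abs{\Z^r:\Lambda}$. Suppose $M$ has $k$
generators. Choose polynomials $h_1,\dots,h_s\in\Z[x_1,\dots,x_r]$
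generating $\ann M$, and let $\delta\ge1$ bound their degrees.

By Minkowski's second theorem, $\Lambda$ contains linearly independent
vectors $\lambda_1,\dots,\lambda_r$ whose $\ell^1$-norms satisfy
\[
1\le d_1\le\dots\le d_r,\qquad d_1\cdots d_r\le r!\,m.
\]
Set $d_0=1$. Fix $\K=\K_p$ and $\chi\colon\Lambda\to\K^*$. Split each
$\lambda_j$ into its positive and negative parts, and let
\[
b_j=x^{\lambda_j^+}-\chi(\lambda_j)\,x^{\lambda_j^-},
\]
a polynomial of degree at most $d_j$. Let $J$ be the ideal of
$R=\K[x_1^{\pm1},\dots,x_r^{\pm1}]$ generated by all the $h_i$ and
$b_j$. The space $\Hom_\Lambda(M,\K_\chi)$ is dual to an $R/J$-module
with $k$ generators. It therefore suffices to bound $\dim_\K R/J$, and
we may assume $J\ne R$.

For $0\le j\le r$, let $Z_j\subseteq(\K^*)^r$ be the zero set of
$h_1,\dots,h_s,b_1,\dots,b_j$. This is the intersection of $V(M,\K)$
with a translate of a subgroup of dimension $r-j$. By
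\eqref{eq:slope},
\begin{equation}
\label{eq:zj}
0\le\dim Z_j\le\gamma\,(r-j).
\end{equation}
For $1\le i\le r$, let $j(i)$ be the least $j$ with
$\dim Z_j\le r-i$.

We choose in turn linear combinations $f_i$ of
$h_1,\dots,h_s,b_1,\dots,b_{j(i)}$, so that the zero set of
$f_1,\dots,f_i$ in the torus has pure dimension $r-i$. This is
possible because the components at the previous stage have dimension
$r-i+1$, so that none lies in $Z_{j(i)}$, and because $\K$ is
infinite. Since $\deg f_i\le\delta d_{j(i)}$, B\'ezout's inequality
gives
\[
\dim_\K R/J\le\dim_\K R/(f_1,\dots,f_r)\le
\delta^r\prod_{i=1}^r d_{j(i)}.
\]

For $j\ge1$, we have $j(i)\ge j$ exactly when $\dim Z_{j-1}>r-i$. This
happens for $\dim Z_{j-1}$ values of $i$. Hence, by \eqref{eq:zj},
\[
\prod_{i=1}^r d_{j(i)}
=\prod_{j=1}^r\Big(\frac{d_j}{d_{j-1}}\Big)^{\dim Z_{j-1}}
\le\prod_{j=1}^r\Big(\frac{d_j}{d_{j-1}}\Big)^{\gamma(r-j+1)}
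=(d_1\cdots d_r)^{\gamma}.
\]
The theorem follows, with $C=k\,\delta^r\,r!$.
\end{proof}

\section{Cohomology of finite-index subgroups}
\label{sec:cohomology}

In this section, $G$ is a finitely generated group with a normal
subgroup $N$ such that
\begin{equation}
\label{eq:setting}
N \text{ is nilpotent of class at most } c,\qquad G/N\cong\Z^r,
\end{equation}
where $c\ge1$. Theorem~\ref{thm:bezout} controls the subgroups that
contain $N$. We show that descending inside $N$ costs only a power of
the logarithm of the index.

\begin{lemma}
\label{lem:mu}
Let $\Lambda\cong\Z^r$ and $\mu=\mu_\Lambda$. Let $X'\le X$ be
$\Z\Lambda$-modules, let $F$ be a finite $\Z\Lambda$-module, and put
$\ell=\log\abs{F}$. Then:
\begin{enumerate}
\item $\mu(X/X')\le\mu(X)\le\mu(X')+\mu(X/X')$.
\item $\mu(F)\le\ell$, and $\mu(X\otimes_{\Z} F)\le\ell\,\mu(X)$ for
the diagonal action.
\item If $X/X'\cong F$, then $\mu(X')\le\mu(X)+(r+1)\ell$.
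\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the left exactness of $\Hom$.

The $\K\Lambda$-module $F^*=\Hom_\Z(F,\K_\chi)$ has dimension at most
$\ell$, and its composition factors are one-dimensional. Since
$\Hom_\Lambda(X\otimes F,\K_\chi)=\Hom_\Lambda(X,F^*)$, part (2)
follows.

For (3), it is enough to note that
\[
\dim\Ext^1_{\Z\Lambda}(F,\K_\chi)\le
\dim H^1(\Lambda,F^*)+\dim\Ext^1_\Z(F,\K)\le r\ell+\ell.\qedhere
\]
\end{proof}

Now let $H\le G$ have finite index. Put $L=H\cap N$, and identify
$\Lambda=H/L$ with its image in $\Z^r$. If $L\le E\le N$ and $H$
normalizes $E$, then conjugation makes $E_{\ab}$ a $\Z\Lambda$-module.

\begin{lemma}
\label{lem:step}
Let $L\le E\le D\le N$ be subgroups normalized by $H$, with
$[D,D]\le E$. Put $\ell=\log\abs{D:E}$. Then
\[
1+\mu_\Lambda(E_{\ab})\le
(r+1)(1+\ell)^{c+1}\big(1+\mu_\Lambda(D_{\ab})\big).
\]
\end{lemma}

\begin{proof}
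Let $F=D/E$. Filter $X_0=E_{\ab}$ by the submodules
$X_{i+1}=[X_i,D]$. Then $X_c=0$, and the commutator map induces
$\Lambda$-equivariant surjections
\[
(X_i/X_{i+1})\otimes F\longrightarrow X_{i+1}/X_{i+2}.
\]
By Lemma~\ref{lem:mu}, we have
$\mu(X_0)\le(1+\ell)^{c-1}\mu(X_0/X_1)$.

The module $X_0/X_1=E/[E,D]$ is central in $D/[E,D]$. Its submodule
$[D,D]/[E,D]$ is therefore a quotient of $F\otimes F$. The
corresponding factor module is $E/[D,D]$, which is the kernel of
$D_{\ab}\to F$. Using Lemma~\ref{lem:mu} again, we get
\[
\mu(X_0/X_1)\le\ell^2+(r+1)\ell+\mu(D_{\ab}).
\]
Since $1+(r+1)\ell+\ell^2\le(r+1)(1+\ell)^2$, the claim follows.
\end{proof}

\begin{theorem}
\label{thm:depth}
Assume \eqref{eq:setting}, and suppose $\gamma=\gamma(N_{\ab})$ is
positive. There is a constant $C$ such that
\[
\dim_\K H^1(H,\K_\chi)\le C\abs{G:H}^{\gamma}
\]
for every finite-index subgroup $H$, every field $\K=\K_p$, and every
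character $\chi\colon H\to\K^*$ that is trivial on $H\cap N$.
\end{theorem}

\begin{proof}
Put $e=\abs{N:L}$ and $m=\abs{\Z^r:\Lambda}$, so that
$\abs{G:H}=em$. Let $N=N_1\ge\dots\ge N_{c+1}=1$ be the lower central
series, and set $E_i=LN_i$. These subgroups are normalized by $H$, and
$[E_i,E_i]\le E_{i+1}$. Apply Lemma~\ref{lem:step} to each of the $c$
steps from $E_1=N$ to $E_{c+1}=L$, and apply Theorem~\ref{thm:bezout}
to $N_{\ab}$. We obtain
\[
\mu_\Lambda(L_{\ab})\le C_1(1+\log e)^{c(c+1)}m^{\gamma}
\le C_2\,(em)^{\gamma},
\]
with constants independent of $H$. The inflation-restriction sequence
gives $\dim H^1(H,\K_\chi)\le r+\mu_\Lambda(L_{\ab})$.
\end{proof}

\section{Counting finite-index subgroups}
\label{sec:counting}

We now turn the bound on cohomology into a bound on the number of
subgroups. As in Mann's work on soluble groups \cite{Ma}, we descend
along chains of maximal subgroups.

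\subsection{Affine representations}
The following count is of the same kind as
\cite[Proposition~7.6]{MS}.

\begin{lemma}
\label{lem:maximal}
Let $H$ be a finitely generated group, and $L$ a nilpotent normal
subgroup with $H/L\cong\Z^r$. Suppose that
$\dim H^1(H,\K_\chi)\le D$, for all $\K=\K_p$ and all characters
$\chi$ of $H/L$. Then $H$ has at most $q^{r+1+D}$ maximal subgroups of
index $q$.
\end{lemma}

\begin{proof}
Let $U$ be such a subgroup. The group induced by $H$ on $H/U$ is
finite, primitive, and soluble. Its Fitting subgroup $S$ is therefore
elementary abelian, acts regularly, and is a simple $H$-module. The
image of $L$ lies in $S$, so $H$ acts on $S$ through the abelian group
$H/L$. By Schur's lemma, we may identify $S$ with $\F_q$, on which $H$
acts by a character $\chi\colon H/L\to\F_q^*$.

Thus $U$ is the stabilizer of $0$ under a representation
$H\to\F_q\rtimes\F_q^*$ with linear part $\chi$. There are at most
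$q^r$ choices for $\chi$. The representations with linear part $\chi$
correspond to the cocycles in $Z^1(H,(\F_q)_\chi)$, a space of
dimension at most $1+D$.
\end{proof}

\subsection{The growth type}
We can now prove the main result.

\begin{theorem}
\label{thm:main}
Let $G$ be a finitely generated group. Suppose a finite-index subgroup
$G_0$ has a nilpotent normal subgroup $N$ with $G_0/N$ abelian. Let
$\gamma=\gamma(N_{\ab})$; if $N=[G_0,G_0]$, this is $\gamma(G_0)$.
\begin{enumerate}
\item If $\gamma=0$, then $G$ has polynomial subgroup growth.
\item If $\gamma>0$, then $G$ has strict growth type $2^{n^{\gamma}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:support}(2), we may shrink $G_0$ so that
$G_0/N\cong\Z^r$. Let $k=\abs{G:G_0}$. A subgroup $H\le G$ is a union
of at most $k$ cosets of $H\cap G_0$. Hence
\[
s_n(G_0)\le s_{kn}(G)\qquad\text{and}\qquad
s_n(G)\le (kn)^k s_n(G_0).
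\]
We may therefore assume $G=G_0$, so that \eqref{eq:setting} holds.

(2) The lower bound follows from Proposition~\ref{prop:lower}, since
$\gamma\le\gamma(G)$.

For the upper bound, join a subgroup $H$ of index $n$ to $G$ by a
chain $G=H_0>H_1>\dots>H_l=H$, each term maximal in the preceding one.
Put $n_i=\abs{G:H_i}$ and $q_i=n_{i+1}/n_i$. There are at most $n^2$
ordered factorizations $n=q_0\cdots q_{l-1}$ with all $q_i\ge2$; this
follows by induction from $\sum_{q\ge2}q^{-2}<1$. By
Theorem~\ref{thm:depth} and Lemma~\ref{lem:maximal}, each
factorization comes from at most
\begin{equation}
\label{eq:chains}
\prod_{i}q_i^{\,r+1+Cn_i^{\gamma}}
=n^{r+1}\exp\Big(C\sum_i n_i^{\gamma}\ln q_i\Big)
\end{equation}
chains. Since $\gamma\ln q\le q^{\gamma}-1$, we have
\[
\sum_i n_i^{\gamma}\ln q_i\le
\frac1\gamma\sum_i\big(n_{i+1}^{\gamma}-n_i^{\gamma}\big)
\le\frac{n^{\gamma}}{\gamma}.
\]
Summing over the indices up to $n$ gives
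$s_n(G)\le n^{r+4}\exp(Cn^{\gamma}/\gamma)$.

(1) The module $N_{\ab}$ has a finite filtration whose factors are
integral domains $\Z[\Z^r]/\p$. Since $\gamma=0$, each of these has
only finitely many homomorphisms to each field $\K_p$. By Noether
normalization, it is a finite field or a subring of a number field.
Thus $N_{\ab}$ has finite Pr\"ufer rank. The lower central factors of
$N$ are quotients of tensor powers of $N_{\ab}$, and so $G$ also has
finite rank, say $\rho$. Lemma~\ref{lem:maximal} now applies to every
finite-index subgroup, with $D=\rho$. The same count of chains gives
$s_n(G)\le n^{r+4+\rho}$.
\end{proof}

By the Lie--Kolchin--Mal'cev theorem, a soluble linear group has a
finite-index subgroup that is triangularizable over the algebraic
closure of the field. Such a subgroup is nilpotent-by-abelian.

\begin{cor}
\label{cor:linear}
Let $G$ be a finitely generated group which is metabelian, or is
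virtually soluble and linear over some field. Then $G$ has either
polynomial subgroup growth, or strict growth type $2^{n^{\gamma}}$ for
a rational number $\gamma\in(0,1]$.
\end{cor}

\begin{example}
Let $p\ge d$, and let $M=\F_p[x,(x-1)^{-1},\dots,(x-d)^{-1}]$, with
the generators of $\Z^d$ acting by $x-1,\dots,x-d$. The support is a
line that lies in no proper coset. Thus $M\rtimes\Z^d$ has exponent
$1/d$, and we recover the growth types of Segal and Shalev.
\end{example}

\begin{example}
Let $M=\F_p[x^{\pm1},y^{\pm1},z^{\pm1}]/(1+x+y+z)$. The support is a
surface in a $3$-torus, but it contains the coset $\{x=-1,\ y=-z\}$.
The exponent of $M\rtimes\Z^3$ is therefore $1$, not $2/3$.

Now let $M=\Z[x^{\pm1},y^{\pm1}]/(2+x+y)$. The support has slope $1/2$
in every odd characteristic, and is a coset in characteristic $2$. The
torsion-free group $M\rtimes\Z^2$ has exponential subgroup growth
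because of this single prime.
\end{example}

\section{Metabelian groups with prescribed exponent}
\label{sec:metabelian}

To realize the exponent $a/b$, we need a subvariety of dimension $a$
in a $b$-torus whose intersections with cosets are as small as
possible. There are infinitely many subtori, and $\K_p$ is countable,
so a very general choice of equations is not available. We use instead
the fact that, in characteristic $p$, the subtori have only finitely
many infinitesimal neighborhoods of the identity of any given order.

\subsection{Varieties in general position}
Fix $\K=\K_p$ and $b\ge1$. View $\T=(\K^*)^b$ as the open torus in
$\PP^b$, with $x_i=X_i/X_0$. Let $\cP$ be the space of polynomials of
degree at most $b$ in $x_1,\dots,x_b$, identified with the space of
forms of degree $b$ in $X_0,\dots,X_b$. The first step in the next
proof is a quantitative case of Tougeron's principle \cite{To} that
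degenerate germs have infinite codimension.

\begin{prop}
\label{prop:general}
For $0\le c\le b$, there are $f_1,\dots,f_c\in\cP$ such that:
\begin{enumerate}
\item For every coset $Y\subseteq\T$ of dimension $c$ and every
$y\in Y$, the ring $\OO_{Y,y}/(f_1,\dots,f_c)$ has length at most
$b^c$.
\item On every coordinate subspace $\Pi\subseteq\PP^b$, including
$\PP^b$ itself, their common zero set has dimension at most
$\dim\Pi-c$. In particular, it is empty if $\dim\Pi<c$.
\end{enumerate}
\end{prop}

\begin{proof}
The case $c=0$ is trivial. Suppose $f_1,\dots,f_c$ have been chosen,
with $c<b$. Condition (2) holds for $f_1,\dots,f_c,f$ when $f$ lies in
a dense open subset of $\cP$. We show that the same is true of (1).
Put $\ell=b^{c+1}$.

\emph{Step 1.} Fix a coset $Y$ of dimension $c+1$ and a point
$y\in Y$. We claim that the polynomials $f\in\cP$ for which
\[
B=\OO_{Y,y}/(f_1,\dots,f_c,f)
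\]
has length greater than $\ell$ lie in finitely many linear subspaces
of codimension at least $b+1$.

Let $\OO=\widehat{\OO}_{Y,y}/(f_1,\dots,f_c)$. We may assume
$\OO\ne0$. Let $u$ be a local equation in $Y$ of a coset of dimension
$c$ through $y$. By induction, $\len\OO/(u)\le b^c$. Hence $\OO$ is a
one-dimensional complete intersection. Let $\p_i$ be its minimal
primes, $e_i$ the length of $\OO_{\p_i}$, and $\nu_i$ the valuation of
the normalization of $\OO/\p_i$. For any $f$ outside the primes
$\p_i$,
\begin{equation}
\label{eq:length}
\len\OO/(f)=\sum_i e_i\,\nu_i(f);
\end{equation}
see \cite[Appendices~A.2--A.3]{Fu}.

Fix $i$. The functions $x_j-y_j$ generate the maximal ideal of $\OO$,
so one of them, say $z$, satisfies $0<\nu_i(z)\le\nu_i(u)$. Every
non-zero linear combination of $1,z,\dots,z^b$ has valuation at most
$b\,\nu_i(u)$. The subspace
$\{f\in\cP\mid\nu_i(f)>b\,\nu_i(u)\}$ therefore has codimension at
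least $b+1$. If $f$ lies in none of these subspaces, then
\eqref{eq:length} gives
$\len\OO/(f)\le b\cdot\len\OO/(u)\le\ell$. This proves the claim.

\emph{Step 2.} Let $q>\ell$ be a power of $p$. Let $\m$ be the maximal
ideal of $\OO_{Y,y}$, and $\m^{[q]}$ the ideal generated by the $q$-th
powers of its elements. Then
\begin{equation}
\label{eq:truncate}
\len B\le\ell\iff \len B/\m^{[q]}B\le\ell.
\end{equation}
Indeed, the right side implies $\len B/\m^qB<q$. Hence
$\m^jB=\m^{j+1}B$ for some $j<q$, and $\m^qB=0$ by Nakayama's lemma.

Write $Y=yT$, and let $T^{\perp}\le\Z^b$ be the lattice of characters
that are trivial on the subtorus $T$. Translation by $y$ identifies
$B/\m^{[q]}B$ with the quotient of the finite-dimensional group
algebra
\[
\K\big[\Z^b/(T^{\perp}+q\Z^b)\big]
\]
by the functions $f_1(yx),\dots,f_c(yx),f(yx)$. There are only
finitely many possibilities for the lattice $T^{\perp}+q\Z^b$. For
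each of them, the pairs $(y,f)\in\T\times\cP$ for which this quotient
has dimension greater than $\ell$ form a closed set, since this is a
rank condition. By Step~1 and \eqref{eq:truncate}, the fiber of this
set over each $y$ has codimension at least $b+1$ in $\cP$. The set
therefore has dimension less than $\dim\cP$, and its projection to
$\cP$ is not dense. Any $f$ outside these finitely many projections
satisfies (1).
\end{proof}

\subsection{The groups}
\label{subsec:groups}
Let $1\le a\le b$ and $c=b-a$. Choose $f_1,\dots,f_c$ as in
Proposition~\ref{prop:general}, and let $\F\subset\K_p$ be a finite
field containing their coefficients. Put
\begin{equation}
\label{eq:gab}
M_{a,b}=\F[x_1^{\pm1},\dots,x_b^{\pm1}]/(f_1,\dots,f_c),\qquad
G_{a,b}=M_{a,b}\rtimes\Z^b.
\end{equation}

\begin{theorem}
\label{thm:rational}
The finitely generated metabelian group $G_{a,b}$ has strict growth
type $2^{n^{a/b}}$.
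\end{theorem}

\begin{proof}
Let $V\subseteq\T$ be the zero set of $f_1,\dots,f_c$. By condition
(2), the zero set in $\PP^b$ has pure dimension $a$ and has no
component in a coordinate hyperplane. Thus $\dim V=a$, and
$\sigma(V)\ge a/b$.

Let $Y$ be a coset of dimension $j$. If $j\le c$, then $Y$ lies in a
coset of dimension $c$, and $V\cap Y$ is finite by (1). If $j>c$, then
$Y$ maps onto a torus of dimension $j-c$, and the fibers are cosets of
dimension $c$. Hence $\dim(V\cap Y)\le j-c\le ja/b$. It follows that
$\sigma(V)=a/b$.

The support of the $\Z[\Z^b]$-module $M_{a,b}$ over $\K_p$ is the
union of the Galois conjugates of $V$, which all have the same slope.
In every other characteristic the support is empty. Now apply
Theorem~\ref{thm:main}.
\end{proof}

\subsection{Finite presentations}
Let $A$ be a finitely generated abelian group. For a homomorphism
$v\colon A\to\R$, put $A_v=\{\lambda\in A\mid v(\lambda)\ge0\}$. A
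finitely generated $\Z A$-module is \emph{tame} if, for every $v\ne0$,
it is finitely generated over at least one of the rings $\Z A_v$ and
$\Z A_{-v}$. Bieri and Strebel \cite{BS} proved two facts:
\begin{enumerate}
\item[(a)] Every extension of a tame module by $A$ is finitely
presented.
\item[(b)] If $G$ is finitely presented and soluble, and $G/N=A$, then
$N_{\ab}$ is tame.
\end{enumerate}

\begin{theorem}
\label{thm:fp}
If $2a\le b$, then $G_{a,b}$ is finitely presented. Conversely, if the
group $G$ of Theorem~\ref{thm:main} is finitely presented, then
$\gamma\le1/2$. Thus the non-polynomial growth types of finitely
presented metabelian groups are exactly the types $2^{n^{\gamma}}$
with $\gamma$ rational and $0<\gamma\le1/2$.
\end{theorem}

\begin{proof}
Suppose $2a\le b$, and let $v\colon A=\Z^b\to\R$ be non-zero. The
numbers $v_0=0$ and $v_i=v(x_i)$, for $1\le i\le b$, are not all
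equal. Replacing $v$ by $-v$ if necessary, we may assume that their
minimum is attained at most $\lfloor(b+1)/2\rfloor\le b-a$ times.
Choose an index $j$ where it is attained, and let
$I=\{i\mid v_i>v_j\}$. Then $\abs{I}\ge a+1$.

By Proposition~\ref{prop:general}(2), the forms $f_1,\dots,f_c$ and
the variables $X_i$ with $i\in I$ have no common zero in $\PP^b$. By
the Nullstellensatz, some power $X_j^k$ lies in the ideal that they
generate over $\F$. Dividing by $X_j^k$, we obtain a relation $1=w$ in
$M_{a,b}$, where $w$ is an $\F$-linear combination of monomials on
which $v$ is positive. For $s$ large, the identity
$x^\lambda=x^\lambda w^s$ expresses any given monomial in terms of
monomials from $A_v$. Hence the finite set $\F$ generates $M_{a,b}$
over $\Z A_v$. The module is tame, and (a) applies.

For the converse, we may assume \eqref{eq:setting}. By (b), the module
$M=N_{\ab}$ is tame over $A=\Z^r$. Suppose that an irreducible
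$W\subseteq V(M,\K)$ has $2\dim W>\dim\langle W\rangle$. The
multiplication map on $W\times W$ has its image in a coset of
dimension $\dim\langle W\rangle$, so it has a fiber of positive
dimension. Thus there are an irreducible curve $Z\subseteq W$ and a
character $y$ with $yZ^{-1}\subseteq W$.

Choose a place of the function field $\K(Z)$ at which some coordinate
has a zero or a pole. The order at this place defines a non-zero
homomorphism $v\colon A\to\Z$. As $Z$ lies in the support, there is a
non-zero $\Z A$-linear map $M\to\K(Z)$. The orders of the elements in
its image are not bounded below, and so $M$ is not finitely generated
over $\Z A_v$. The curve $yZ^{-1}$ gives the same conclusion for $-v$.
This contradicts tameness.
\end{proof}

\section{Soluble groups of derived length three}
\label{sec:three}

Finally, we show that one more abelian layer removes the rationality
restriction.

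\begin{theorem}
\label{thm:three}
Let $\eps>0$. Let $g\colon[1,\infty)\to[1,\infty)$ be a function such
that $g(x)/x^{\eps}$ is non-decreasing, and $g(x)\le x^{1-\eps}$ for
large $x$. There is a finitely generated, residually finite, soluble
group of derived length at most $3$ whose growth type is $2^{g(n)}$.
\end{theorem}

The group will be an extension of a cyclic module by a metabelian
group of slow growth. We choose the finite quotients of the module one
at a time, and then assemble them diagonally. The diagonal
construction goes back to B.~H.~Neumann \cite{Ne}, and was applied to
subgroup growth by Pyber \cite{Py}, with alternating groups as
factors.

\subsection{The base group}
Choose $b\ge1/\eps$, and let $Q=B\rtimes\Z^b$ be the group $G_{1,b}$
of \S\ref{subsec:groups}, for the prime $p=2$. Thus $B$ is a countably
infinite, elementary abelian $2$-group. Let $P=Q\times\langle t\rangle$,
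with $t$ of infinite order. The factor $\langle t\rangle$ does not
change the slope of the support of $B$. By Theorem~\ref{thm:main},
\begin{equation}
\label{eq:base}
\log s_n(P)=O(n^{\eps}).
\end{equation}

Let $H\le P$ have finite index, and let $X$ be a finite
$\F_3H$-module. Then $H^1(H\cap B,X)=0$, since $B$ has exponent $2$.
As $H/(H\cap B)\cong\Z^{b+1}$, we get
\begin{equation}
\label{eq:h1}
\dim H^1(H,X)\le(b+1)\dim X.
\end{equation}
In this section, all dimensions are taken over $\F_3$.

The compact group $\widehat B=\Hom(B,\F_3^*)$ is a Cantor set, and
$\F_3B$ is the ring of locally constant $\F_3$-valued functions on it.
Call a character \emph{periodic} if its $\Z^b$-orbit is finite.
Equivalently, it is trivial on a submodule of finite index. There are
countably many periodic characters, because $B$ is a countable
Noetherian module. They form a dense subgroup, because finitely
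generated metabelian groups are residually finite \cite{Ha}. We may
therefore choose periodic characters $\chi_1,\chi_2,\dots$ that
converge to a non-periodic one.

Let $U_i$ be the $\F_3Q$-module with a basis $\{e_\chi\}$ indexed by
the orbit of $\chi_i$, where $\Z^b$ permutes the basis and $B$ acts on
$e_\chi$ through $\chi$. Starting with the trivial character, and
repeating each term finitely often, we arrange that the image of $Q$
in $\GL(U_i)$ has order at most $i$. In particular, $\dim U_i\le i$.

\subsection{Finite modules}
For an $\F_3P$-module $X$, put
\[
D_X(n)=\sup\,\dim\Hom_H(X,S),
\]
where $H\le P$ has finite index, $S$ is a finite simple
$\F_3H$-module, and $\abs{P:H}\cdot\abs{S}\le n$. An empty supremum
is $0$.

Set $m_i=3^{i^2}-1$ and $n_i=3im_i$. Note that $n_i\le m_{i+1}$ and
$2n_i\le n_{i+1}$. Over $\F_3$, the $m_i$-th cyclotomic polynomial is
a product of $\phi(m_i)/i^2$ distinct irreducible factors of degree
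$i^2$. Order these factors, let $h_{i,k}$ be the product of the first
$k$, and define the $P$-module
\[
X_{i,k}=U_i\otimes\F_3[t]/(h_{i,k}),\qquad 0\le k\le\phi(m_i)/i^2.
\]

\begin{lemma}
\label{lem:blocks}
Let $X=X_{i,k}$.
\begin{enumerate}
\item If $S$ is a composition factor of $X$ over a finite-index
subgroup $H$, then $\abs{P:H}\cdot\abs{S}>m_i$. Thus $D_X(n)=0$ for
$n\le m_i$.
\item $D_X(n)\le\dim X$, with equality for $n\ge n_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Some power $t^j$ with $1\le j\le\abs{P:H}$ lies in $H$. Being
central, it acts on $S$ as an element of the field $\End_H(S)$, and so
its order on $S$ is less than $\abs{S}$. On the other hand, every
eigenvalue of $t$ on $X$ has order $m_i$.

(2) The inequality holds because $\dim\End_H(S)\le\dim S$. For
equality, take $S=\F_3$, and let $H$ be the kernel of the action on
$X$, which has index at most $im_i$.
\end{proof}

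Let $k_i$ be the largest $k$ such that $D_{X_{i,k}}(n)\le g(n)$ for
all $n$, and put $X_i=X_{i,k_i}$. By Lemma~\ref{lem:blocks}(2), we
have $\dim X_i\le g(n_i)$. For large $i$, this is less than
$\phi(m_i)$, and so the module $X_{i,k_i+1}$ is defined. It is the
direct sum of $X_i$ and a module of dimension at most $i^3$. By the
maximality of $k_i$, and since $g(n)\ge n^{\eps}$, there is for each
large $i$ an integer $n_i'>m_i$ with
\begin{equation}
\label{eq:saturate}
D_{X_i}(n_i')\ge g(n_i')-i^3\ge\tfrac12\,g(n_i').
\end{equation}

\subsection{The diagonal module}
Let $M$ be the $P$-submodule of $\prod_iX_i$ generated by the single
element $\xi=(e_{\chi_i}\otimes1)_{i\ge1}$.

\begin{lemma}
\label{lem:diagonal}
The module $M$ contains $\bigoplus_iX_i$. Every homomorphism from $M$
to a finite $\F_3P$-module factors through the projection to finitely
many of the $X_i$.
\end{lemma}

\begin{proof}
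For $x\in M$ and $\chi\in\widehat B$, let $x_\chi\in\prod_iX_i$ be
obtained by taking the $\chi$-eigencomponent in each coordinate. A
periodic character lies in the orbit of $\chi_i$ for only finitely
many $i$, since the limit of the $\chi_i$ is not periodic. Hence
$x_\chi\in\bigoplus_iX_i$.

The set $\{\chi\mid x_\chi\ne0\}$ lies in finitely many translates of
$\{\chi_1,\chi_2,\dots\}$, so it has no periodic accumulation point.
Let $\Xi$ be a finite set of periodic characters. If $\eta\in\F_3B$ is
the indicator function of a sufficiently small clopen neighborhood of
$\Xi$, then
\begin{equation}
\label{eq:cutoff}
\eta x=\sum_{\chi\in\Xi}x_\chi.
\end{equation}

Taking $x=\xi$ and $\Xi=\{\chi_i\}$, we see that $M$ contains the sum
of the generators of the finitely many $X_j$ with $\chi_j=\chi_i$. The
polynomials $h_{j,k_j}$ are pairwise coprime, so $M$ contains each of
these generators. This proves the first claim.

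Now let $\psi\colon M\to X$ be a homomorphism to a finite module. The
characters of $B$ that occur in $X$ form a finite set $\Xi$ of
periodic characters. The element $\eta$ in \eqref{eq:cutoff} acts as
the identity on $X$. Hence $\psi(x)=\sum_{\chi\in\Xi}\psi(x_\chi)$,
which depends only on a fixed finite set of coordinates of $x$.
\end{proof}

A finite-index $H$-submodule of $M$ contains a finite-index
$P$-submodule, namely the intersection of its translates. The lemma
therefore gives $\Hom_H(M,S)=\bigoplus_i\Hom_H(X_i,S)$, for every pair
$(H,S)$ as above. Thus $D_M\ge D_{X_i}$ for each $i$. Moreover, at
most one index $i$ satisfies $m_i<n<n_i$, and so
\begin{equation}
\label{eq:dm}
D_M(n)\le g(n)+\sum_{n_i\le n}g(n_i)
\le g(n)\Big(1+\sum_{n_i\le n}(n_i/n)^{\eps}\Big)\le Cg(n).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $G=M\rtimes P$. This group is finitely generated, residually
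finite, and soluble of derived length at most $3$.

Take a pair $(H,S)$ attaining $D_M(n)$. Each non-zero homomorphism
$\psi\in\Hom_H(M,S)$ gives a subgroup $\ker\psi\rtimes H$ of index at
most $n$ in $G$. Fewer than $\abs{S}\le n$ homomorphisms share a
kernel. Hence $s_n(G)\ge(3^{D_M(n)}-1)/n$. By \eqref{eq:saturate}, we
have $s_n(G)\ge2^{g(n)/2}$ for infinitely many $n$.

For the upper bound, let $E\le G$ have index at most $n$. Let $H$ be
its image in $P$, of index $m$, and let $M'=E\cap M$, of index
$e\le n/m$ in $M$. The number of choices for $H$ is bounded by
\eqref{eq:base}. Given $H$ and $M'$, the subgroup $E$ is determined by
a cocycle $H\to M/M'$. By \eqref{eq:h1}, there are at most $n^{b+2}$
such cocycles. It remains to count the submodules $M'$, for fixed $H$.

Choose a series $M=M_0>M_1>\dots>M_l=M'$ of $H$-submodules with simple
factors $S_j=M_{j-1}/M_j$. Here $l\le\log n$. By
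Lemmas~\ref{lem:diagonal} and \ref{lem:blocks}(1), each $S_j$ is a
composition factor of some $X_i$ with $m_i<n$. As $\dim X_i\le im_i$,
there are at most $n^3$ possibilities for $S_j$. Once $M_{j-1}$ and
$S_j$ are chosen, $M_j$ is the kernel of an element of
$\Hom_H(M_{j-1},S_j)$. By \eqref{eq:dm} and \eqref{eq:h1}, this space
has dimension at most
\begin{multline*}
\dim\Hom_H(M,S_j)+\dim H^1\big(H,\Hom(M/M_{j-1},S_j)\big)\\
\le Cg(m\abs{S_j})+(b+1)(\log n)^2.
\end{multline*}
Finally, $m\abs{S_j}/n\le\abs{S_j}/e\le3^{1-l}$, and so
\[
\sum_{j=1}^{l}g(m\abs{S_j})\le l\,3^{(1-l)\eps}g(n)=O(g(n)).
\]
Altogether,
$\log s_n(G)=O\big(n^{\eps}+(\log n)^3+g(n)\big)=O(g(n))$.
\end{proof}

Taking $g(x)=x^{\gamma}$, and using $G_{1,1}$ for the endpoint, we
obtain:

\begin{cor}
For every real number $\gamma\in(0,1]$, there is a finitely generated
soluble group of derived length at most $3$ and growth type
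$2^{n^{\gamma}}$. If $\gamma$ is irrational, no such group is
metabelian or linear.
\end{cor}

\end{document}
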